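\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

\title{Moduli of K-stable Fano maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct projective moduli spaces of K-polystable Fano quasimaps, for domains of any dimension and any projective target. They compactify the moduli spaces of K-stable Fano maps. Earlier constructions required the domain to be a curve.
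\end{abstract}
\maketitle

\section{Introduction}
Let $Y\subset\mathbf{P}^r$ be a complex projective scheme, and $c>0$ a rational number. A morphism $p:X\to Y$ from a projective klt variety is a \emph{Fano map} if $-K_X-c\,p^*\cO(1)$ is ample. Dervan-Ross~\cite{DR} defined K-stability for maps, with a view to higher dimensional analogues of Kontsevich's moduli spaces. For a Fano map with smooth domain, this is the stability condition attached to the twisted K\"ahler-Einstein equation
\[ \mathrm{Ric}(\omega)=\omega+c\,p^*\omega_{FS}, \]
of the type studied by Ross-Sz\'ekelyhidi~\cite{RS}.

The problem we address is whether K-stable Fano maps have a separated moduli space, and how to compactify it. Limits of maps can have base points, so we work with \emph{quasimaps} $(X,\Delta,T,s)$, in the spirit of \cite{CKM}. Here $\Delta$ is a boundary divisor, $T$ is a rank one reflexive sheaf, and $s$ is a non-zero $(r+1)$-tuple of sections of $T$ satisfying the equations of $Y$. We require $L=-(K_X+\Delta+cT)$ to be ample. Our result is as follows.

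\begin{thm}\label{thm:main}
Fix $Y$, $c$, a dimension $n$, a volume $v>0$, and a sufficiently divisible integer $N$. The K-semistable quasimaps to $Y$ with $\dim X=n$, $L^n=v$ and $N\Delta$ integral form an Artin stack $\cQ$ of finite type. It has a projective good moduli space $Q$, whose closed points correspond to the K-polystable quasimaps, and the CM line bundle descends to an ample $\mathbf{Q}$-line bundle on $Q$. The K-stable maps form an open substack, whose coarse moduli space is an open subscheme of $Q$.
\end{thm}

The definitions are given in Sections~\ref{sec:Kstability} and \ref{sec:stack}. The condition $\Delta=0$ is open and closed, so in particular K-stable Fano maps have quasi-projective moduli. When $T$ is trivial, Theorem~\ref{thm:main} is the K-moduli theorem for log Fano pairs, completed by Liu-Xu-Zhuang~\cite{LXZ} (see Xu~\cite{XuBook} for an account), and we use this case as an input. If instead $K_X+c\,p^*\cO(1)$ is ample, projective moduli spaces of maps were obtained by Alexeev~\cite{Alexeev} for surfaces and by Dervan-Ross~\cite{DR} in general. In the Fano case, K-moduli spaces of quasimaps from curves were constructed by Hashizume-Hattori~\cite{HH} and Hattori-Maeda~\cite{HM}. To our knowledge Theorem~\ref{thm:main} is new in every dimension $n\geq2$.

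The starting point is an idea from \cite{RS}, which builds on Datar-Sz\'ekelyhidi~\cite{DSz}. The twisting form is an average of divisors, and any one degeneration sees it as a generic one of these divisors. To treat all degenerations at once, \cite{RS} replaces the form by $m$ divisors in general position, at the cost of an error $O(1/m)$ in the Futaki invariant. In Section~\ref{sec:Kstability} we show that no semistability is lost in this way once $m>\max\{n,c\}$. The reason is that $m$ generic divisors are permuted by a Galois group, and by a theorem of Zhuang~\cite{Zhuang} an unstable pair has a destabilizer that is Galois invariant. In Section~\ref{sec:mainproof} we use this to cover $\cQ$ by charts that are affine over the K-moduli stack of pairs. The charts are modeled on those of Fulton-Pandharipande~\cite{FP} for stable maps from curves. Symmetry between the $m$ divisors then also gives properness and projectivity.

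\section{K-stability}\label{sec:Kstability}
In this section the ground field is any algebraically closed field containing $\mathbf{C}$. We write $V=H^0(\mathbf{P}^r,\cO(1))$.

\begin{defn}
A quasimap $q=(X,\Delta,T,s)$ to $Y$ consists of a normal projective variety $X$, an effective $\mathbf{Q}$-divisor $\Delta$, a rank one reflexive sheaf $T$, and a non-zero linear map $s:V\to H^0(X,T)$ satisfying the homogeneous equations of $Y$, such that $L=-(K_X+\Delta+cT)$ is $\mathbf{Q}$-Cartier and ample. It is a map if $T$ is a line bundle generated by $s$. Isomorphisms are isomorphisms of $(X,\Delta,T)$ that preserve $s$.
\end{defn}

For $x\in V$ with $s(x)\neq0$, let $D_x$ be the divisor of $s(x)$. For a tuple $a=(a_1,\ldots,a_m)$ of such elements, set
\[ \Delta_a=\Delta+\frac{c}{m}\sum_{i=1}^m D_{a_i}, \]
so that $-(K_X+\Delta_a)\sim_{\mathbf{Q}}L$. Given a valuation $w$ on the function field of $X$, define
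\[ \mu_w(x)=\max_{y\in V,\ s(y)\neq0} w\left(\frac{s(x)}{s(y)}\right),\qquad \mu_w(a)=\frac1m\sum_{i=1}^m\mu_w(a_i). \]
These numbers are non-negative, and $\mu_w(x)=0$ for all $x$ outside a proper linear subspace of $V$. We write $\mu_E$ when $w=\ord_E$.

The divisors $D_x$ and $D_y$ differ by the divisor of $s(x)/s(y)$. Hence for each prime divisor $E$ over $X$ there is a number $A_q(E)$, independent of $m$ and $a$, such that the log discrepancies satisfy
\begin{equation}\label{eq:A}
A_{X,\Delta_a}(E)=A_q(E)-c\,\mu_E(a).
\end{equation}
We call $q$ \emph{log Fano} if $A_q(E)>0$ for all $E$. As usual we write
\[ S(E)=\frac{1}{v}\int_0^\infty\mathrm{vol}(L-tE)\,dt,\qquad v=L^n. \]

Next let $(\cX,\cL)$ be a test configuration for $(X,L)$. We always take these to be normal and ample, and we compactify them over $\mathbf{P}^1$. The Donaldson-Futaki invariant for the pair $(X,\Delta_a)$ is
\[ DF_a(\cX,\cL)=\frac1v\left(\frac{n}{n+1}\cL^{n+1}+\cL^n\cdot(K_{\cX/\mathbf{P}^1}+\overline{\Delta}_a)\right), \]
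where the bar denotes closure. Comparing the closures of $D_x$ and $D_y$ using the function $s(x)/s(y)$, we find a number $DF_q(\cX,\cL)$ such that
\begin{equation}\label{eq:DF}
DF_a(\cX,\cL)=DF_q(\cX,\cL)-\frac cv\sum_{Z}\mu_Z(a)\,\cL^n\cdot Z.
\end{equation}
Here $Z$ runs over the components of the central fiber. So $DF_q$ is both the largest and the generic value of $DF_a$. This is the algebraic form of \cite[Proposition 7]{RS}, and for a map $DF_q$ is the invariant of \cite{DR}, up to normalization.

\begin{defn}
A log Fano quasimap $q$ is K-semistable if $DF_q\geq0$ for all test configurations. It is K-polystable if in addition equality holds only for the product configurations given by one-parameter subgroups of $\Aut(q)$, and K-stable if equality holds only for trivial configurations.
\end{defn}

We will use the following known results on a log Fano pair $(X,\Gamma)$.
\begin{itemize}
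\item[(a)] K-semistability is equivalent to $A_{X,\Gamma}(E)\geq S(E)$ for all $E$ \cite{Fujita,Li}. It is unaffected by extending the algebraically closed ground field, and it is an open condition in $\mathbf{Q}$-Gorenstein families \cite{BLX,XuQM}.
\item[(b)] Suppose that the pair is defined over a field of characteristic zero, and is not K-semistable over the algebraic closure. Then there is a geometrically irreducible divisor $E$ over $X$, defined over the given field, which is an lc place of a $\mathbf{Q}$-complement and satisfies $A_{X,\Gamma}(E)<S(E)$ \cite[Theorem 1.2]{Zhuang}.
\item[(c)] An lc place $E$ of a $\mathbf{Q}$-complement induces a test configuration with integral central fiber, whose valuation restricts to $\ord_E$ on $X$. Its Donaldson-Futaki invariant is $A_{X,\Gamma}(E)-S(E)$ \cite{Fujita,BLX}.
\item[(d)] If the pair is K-semistable, then a test configuration with vanishing Donaldson-Futaki invariant is special \cite{LX,Fujita}, and its central fiber is K-semistable \cite[Lemma 3.1]{LWX}.
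\end{itemize}

In \eqref{eq:DF} the meaning of ``generic'' depends on the test configuration. The next result shows that for semistability one choice of $a$ is enough.

\begin{prop}\label{prop:bertini}
Let $q$ be a log Fano quasimap, and $m$ an integer with $m>c$ and $m>\min\{n,r\}$. The following are equivalent.
\begin{enumerate}
\item $q$ is K-semistable.
\item $A_q(E)\geq S(E)$ for all prime divisors $E$ over $X$.
\item $(X,\Delta_a)$ is a K-semistable log Fano pair for some $a\in V^m$.
\item $(X,\Delta_a)$ is a K-semistable log Fano pair for general $a\in V^m$.
\end{enumerate}
\end{prop}
\begin{proof}
Clearly (4) implies (3), and by \eqref{eq:A} and \eqref{eq:DF}, (3) implies both (1) and (2). We suppose that (4) fails, and show that (1) and (2) fail.

Take a log resolution $\pi:X'\to X$ of $\Delta$ and of the linear system defined by $s$. The moving part of this system is basepoint free on $X'$. Let $P_x$ be its member corresponding to $x\in V$, so that $\mu_E(x)=\ord_E(P_x)$. We have
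\[ \pi^*(K_X+\Delta_a)=K_{X'}+\Delta'+\frac cm\sum_i P_{a_i}, \]
where $\Delta'$ is independent of $a$, has simple normal crossing support, and has coefficients less than one. Since $c<m$, Bertini's theorem shows that $(X,\Delta_a)$ is klt for general $a$. Since $m>\min\{n,r\}$, the $P_{a_i}$ have no common point for general $a$, and then
\begin{equation}\label{eq:min}
\min_i\mu_E(a_i)=0\quad\text{for every }E.
\end{equation}

Now let $K$ be the function field of $V^m$, and let $a$ be the tautological $K$-point of $V^m$. The previous paragraph applies to this $a$. By (a), the log Fano pair $(X_K,\Delta_a)$ is not K-semistable over $\overline{K}$. The symmetric group $\fS_m$ acts on $K$ and permutes the divisors $D_{a_i}$, so this pair is defined over the fixed field $K^{\fS_m}$. We apply (b) over the fixed field. This gives a divisor $E$ over $X_K$ which is an lc place of a complement and satisfies $A_{X,\Delta_a}(E)<S(E)$, and for which $\ord_E$ is $\fS_m$-invariant.

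Fix $y\in V$ with $s(y)\neq0$. The functions $s(a_i)/s(y)$ are permuted by $\fS_m$, so they have the same order along $E$. It follows that the $\mu_E(a_i)$ are all equal, and by \eqref{eq:min} they are all zero.

We spread out $E$, the complement, and a log resolution over an open subset of $V^m$, and restrict to a general closed point $b$. Log discrepancies are unchanged, as are the orders of any finite set of rational functions, while $S$ can only increase, by semicontinuity of $h^0$. We obtain an lc place $E_b$ of a complement of $(X,\Delta_b)$ with $\mu_{E_b}(b)=0$, and so
\[ A_q(E_b)=A_{X,\Delta_b}(E_b)<S(E_b). \]
Thus (2) fails. By (c) and \eqref{eq:DF}, the test configuration induced by $E_b$ has $DF_q=DF_b<0$, so (1) fails too.
\end{proof}

The bound $m>n$ is sharp. For the identity map of $\mathbf{P}^n$ and $c<n+1$ condition (2) holds, but if $m\leq n$ then each hyperplane $D_{a_i}$ has log discrepancy at most $1-c/m$, which is less than $S(D_{a_i})=1-c/(n+1)$.

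Although we do not need it below, we record a consequence for the greatest Ricci lower bound $R(X)$. Donaldson~\cite{Don} conjectured that $R(X)$ is also the threshold for cone angles along a smooth anticanonical divisor, and Sz\'ekelyhidi~\cite{Sz} gave a counterexample. The corresponding statement for sufficiently divisible multiples of $-K_X$ is proved in \cite{BLZ,LXZ}. We get an explicit multiple.

\begin{cor}
Let $X$ be a Fano manifold with $R(X)<1$, and suppose that $|-\ell K_X|$ is basepoint free. If $m>n$, then $(X,\frac{1-R(X)}{m\ell}D)$ is K-semistable for general $D\in|-m\ell K_X|$.
\end{cor}
\begin{proof}
The number $R(X)$ equals the stability threshold of $X$ \cite{BBJ,CRZ}, and it is rational \cite{LXZ}. So the map given by $|-\ell K_X|$, with $c=(1-R(X))/\ell$, satisfies condition (2) of Proposition~\ref{prop:bertini}. The conclusion then holds for a sum of $m$ general members of $|-\ell K_X|$, and hence for general $D$ by openness.
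\end{proof}

\section{Proof of the main result}\label{sec:mainproof}
From now on $V$ is a complex vector space, and we fix an integer $m$ with $m-1>\max\{r,c\}$. Proposition~\ref{prop:bertini} then applies to tuples of length $m$ and of length $m-1$. The divisibility required in Theorem~\ref{thm:main} is that $Nc/m$ and $Nc/(m-1)$ are integers.

\subsection{The moduli stack}\label{sec:stack}
Let $X\to B$ be a flat projective morphism of noetherian $\mathbf{C}$-schemes, with normal connected geometric fibers. An open subset of $X$ is \emph{big} if its complement has codimension at least two in each fiber. Sections of a line bundle on $X$ extend uniquely from a big open subset. A \emph{Mumford divisor} is the closure of an effective relative Cartier divisor on a big open subset.

We need these properties of Koll\'ar's K-flatness condition \cite[Theorem 7.3 and 7.4]{Kollar}. It holds for all Mumford divisors if $B$ is reduced, and for relative Cartier divisors over any $B$. It is preserved by base change, by sums, and by linear equivalence. The K-flat divisors of bounded degree are parametrized by a separated $B$-scheme of finite type.

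Let $\cM$ be the stack of families $(X,\Gamma)\to B$ of K-semistable log Fano pairs of dimension $n$ and volume $v$. Here $N\Gamma$ is K-flat, and for $k$ divisible by $N$ the sheaves $\omega_{X/B}^{[k]}(k\Gamma)$ are flat and commute with base change. The K-moduli theorem \cite{LXZ,XZ,XuBook} says that $\cM$ is an Artin stack of finite type with affine diagonal, that it has a projective good moduli space $M$, and that the CM line bundle descends to an ample $\mathbf{Q}$-line bundle $\Lambda_M$ on $M$.

\begin{defn}
An object of $\cQ(B)$ consists of $X\to B$ as above, a K-flat divisor $N\Delta$, a line bundle $T$ on a big open subset (which we allow to shrink), and a linear map $s:V\to H^0(T)$ satisfying the equations of $Y$, such that the following hold.
\begin{enumerate}
\item The geometric fibers are K-semistable quasimaps of dimension $n$ and volume $v$.
\item For $x\in V$, the divisor $D_x$ is K-flat over the open set of $B$ on which $s(x)$ is fiberwise non-zero.
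\item For $k$ divisible by $N$, the pushforward of $\omega_{X/B}^{k}(k\Delta)\otimes T^{kc}$ to $X$ is flat and commutes with base change.
\end{enumerate}
\end{defn}

Let $a$ be a tuple of length $m$ or $m-1$ that spans $V$. We define $\cQ_a\subset\cQ$ by the conditions that each $s(a_i)$ is fiberwise non-zero, and that the fibers of $(X,\Delta_a)$ are K-semistable log Fano pairs. These conditions are open by (a), and we have a morphism
\[ \cQ_a\to\cM,\qquad q\mapsto(X,\Delta_a). \]
For a field $\kappa\supset\mathbf{C}$, any non-empty open subset of an affine space over $\kappa$ contains the general complex point. So Proposition~\ref{prop:bertini} implies that
\begin{equation}\label{eq:charts}
\text{any finite set of points of $\cQ$ lies in $\cQ_a$, for general $a$.}
\end{equation}

To describe these charts, let $\cW$ be the stack of families $(X,\Delta,T,\sigma_1,\ldots,\sigma_m)$. Here the $\sigma_i$ are fiberwise non-zero sections of $T$, the divisors $N\Delta$ and $\dv\sigma_i$ are K-flat, and $(X,\Delta+\frac cm\sum\dv\sigma_i)$ is a family in $\cM$. The group $\fS_m$ permutes the sections, and the torus $\mathbf{G}=(\mathbf{C}^*)^m/\mathbf{C}^*$ rescales them. Both actions preserve the morphism $\cW\to\cM$. Let $V^m_\circ\subset V^m$ be the open set of tuples that span $V$.

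\begin{lem}\label{lem:affine}
The stack $\cW$ is a $\mathbf{G}$-torsor over a stack that is finite over $\cM$. In particular $\cW\to\cM$ is affine and of finite type. Setting $\sigma_i=s(a_i)$ identifies
\[ \cQ_\circ=\{(q,a)\in\cQ\times V^m_\circ\,:\,q\in\cQ_a\} \]
with a closed substack of $\cW\times V^m_\circ$.
\end{lem}
\begin{proof}
Let $(X,\Gamma)\to B$ be a family in $\cM$, with $B$ affine and of finite type. We first choose a decomposition
\[ N\Gamma=N\Delta+\frac{Nc}{m}(D_1+\cdots+D_m) \]
with $N\Delta$ and the $D_i$ K-flat. The degrees are bounded, so such decompositions form a closed subscheme $B'$ of a product of Koll\'ar's parameter schemes. Each geometric fiber of $B'\to B$ is finite. Over a discrete valuation ring, a decomposition on the generic fiber extends by taking closures, since the special fiber is smooth in codimension one and the base is reduced. So $B'\to B$ is proper, and hence finite.

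Given the $D_i$, a choice of $(T,\sigma_1,\ldots,\sigma_m)$ with $\dv\sigma_i=D_i$ is equivalent to a choice of the ratios $\sigma_i/\sigma_1$. These are rational functions with divisors $D_i-D_1$ on a big open set. Working locally on $B'$, choose a relatively ample line bundle $H$, whose positive powers have no higher cohomology on the fibers, and a fiberwise non-zero section $h_1$ of $H$ vanishing on $D_1$. After any base change, $h_i=h_1\sigma_i/\sigma_1$ extends to a section of $H$. So the possible ratios correspond to the fiberwise non-zero sections $h_2,\ldots,h_m$ of $H$ with
\[ \dv h_i+D_1=\dv h_1+D_i. \]
This is an equality of K-flat divisors, so it defines a closed subscheme $B_i$ in the projective bundle of sections of $H$. Each geometric fiber of $B_i\to B'$ has at most one point, so $B_i$ is finite over $B'$. The sections $(h_2,\ldots,h_m)$ themselves form a $\mathbf{G}$-torsor over $B_2\times_{B'}\cdots\times_{B'}B_m$. This proves the first two statements.

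For the last statement, the $\sigma_i$ are of the form $s(a_i)$ precisely when they satisfy the linear relations among the $a_i$, and then $s$ is unique. These relations and the equations of $Y$ are homogeneous polynomial equations in the $h_i$, so they are closed conditions. When they hold we get a family in $\cQ$. Indeed, the fibers are log Fano by \eqref{eq:A} and K-semistable by \eqref{eq:DF}. Each $D_x$ is linearly equivalent to $D_1$, and so is K-flat. Finally the sheaves in condition (3) are isomorphic to $\omega_{X/B}^{[k]}(k\Gamma)$.
\end{proof}

\subsection{The good moduli space}
We use the following results of Alper~\cite{Alper} and Alper-Halpern-Leistner-Heinloth~\cite{AHH}, for an Artin stack of finite type over $\mathbf{C}$ with affine diagonal. Write $\Theta=[\mathbf{A}^1/\mathbf{C}^*]$. For a discrete valuation ring $R$ with uniformizer $t$, write
\[ \Theta_R=\Theta\times\Spec R,\qquad \overline{ST}_R=\big[\Spec\big(R[x,y]/(xy-t)\big)/\mathbf{C}^*\big], \]
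where $x,y$ have weights $1,-1$. A separated good moduli space exists if and only if every morphism from the complement of the closed point in $\Theta_R$ or $\overline{ST}_R$ extends uniquely over that point. Each fiber over the good moduli space then contains a unique closed point, with reductive stabilizer, and every $\mathbf{C}$-point of the fiber degenerates to it along a morphism from $\Theta$. Moreover, if $R$ is essentially of finite type over $\mathbf{C}$, a generic lift of an $R$-point of the good moduli space extends to a lift over $R$, after a finite extension of $R$.

\begin{prop}
The stack $\cQ$ is algebraic, of finite type, and has affine diagonal. It admits a separated good moduli space $Q$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:affine}, for $a\in V^m_\circ$ the chart $\cQ_a$ is affine and of finite type over $\cM$. So it is an algebraic stack with affine diagonal, and it has a good moduli space that is affine over $M$, hence separated. By \eqref{eq:charts} these open substacks cover $\cQ$, so $\cQ$ is algebraic and locally of finite type. It is quasi-compact, being the image of the finite type stack $\cQ_\circ$. Again by \eqref{eq:charts}, the products $\cQ_a\times\cQ_a$ cover $\cQ\times\cQ$, so the diagonal is affine.

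The complement of the closed point in $\Theta_R$ or $\overline{ST}_R$ has only three points. By \eqref{eq:charts}, any morphism from it to $\cQ$ factors through some $\cQ_a$, and there it extends. The extension is unique in $\cQ$, since the diagonal is affine and the missing point has codimension two in a regular stack.
\end{proof}

\begin{prop}\label{prop:closed}
The closed points of $\cQ$ are the K-polystable quasimaps. Each chart $\cQ_a$ is the preimage of an open subspace $Q_a\subset Q$.
\end{prop}
\begin{proof}
Let $q\in\cQ_a(\mathbf{C})$, and let $(\cX,\cL)$ be a test configuration with $DF_q=0$. Since $DF_a\geq0$, Equation~\eqref{eq:DF} shows that $DF_a=0$, and that $\mu_Z(a)=0$ for every component $Z$ of the central fiber. By (d), $\cX$ is a special test configuration for $(X,\Delta_a)$ with K-semistable central fiber. We extend $T$ to $\cX$ so that $s$ is regular and non-zero on the central fiber. As $\mu_Z(a)=0$, none of the $s(a_i)$ vanishes identically there. So we obtain a morphism $\Theta\to\cQ_a$.

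Conversely, a morphism $\Theta\to\cQ$ with general fiber $q$ factors through some chart $\cQ_b$, by \eqref{eq:charts}. It therefore gives a special test configuration for $(X,\Delta_b)$ with K-semistable central fiber $Z$, and with $\mu_Z(b)=0$. Hence $DF_q=DF_b=0$.

Thus test configurations with $DF_q=0$ correspond to morphisms $\Theta\to\cQ$ with general fiber $q$, and these factor through \emph{every} chart containing $q$. If $q$ is a closed point, such a morphism factors through the classifying stack of $\Aut(q)$, so it is a product. If $q$ is not closed, its degeneration to a closed point is not a product. This proves the first claim. We also see that if $\cQ_a$ contains $q$, then it contains the closed point in the fiber of $q$ over $Q$. Being open, it contains the whole fiber, and the second claim follows.
\end{proof}

In particular $Q_a$ is the good moduli space of $\cQ_a$. We have morphisms $Q_a\to M$, and they are affine when $a$ has length $m$.

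The charts are not proper, because in a K-semistable limit of the pairs $(X,\Delta_a)$ the sections $s(a_i)$ may vanish to different orders along the special fiber. For generic $a$, symmetry allows us to avoid this.

\begin{prop}
The space $Q$ is proper.
\end{prop}
\begin{proof}
Let $R$ be the local ring of a smooth curve at a closed point, with fraction field $F$, and let $q\in\cQ(F)$. It is enough to extend $q$ over some discrete valuation ring dominating $R$.

By Lemma~\ref{lem:affine}, $\cW$ has a good moduli space $W=\Spec_M\cA$, where
\[ \cA=\bigoplus_\chi\cA_\chi \]
is an $\cO_M$-algebra graded by the characters of $\mathbf{G}$, and $\cA_0$ is finite over $\cO_M$. The characters are the vectors $\chi\in\mathbf{Z}^m$ with $\sum\chi_i=0$. The group $\fS_m$ acts on $\cA$ over $\cO_M$, permuting the entries of $\chi$.

Let $R'$ be the localization of $R[V^m]$ at the prime generated by a uniformizer of $R$. This is a discrete valuation ring, with fraction field $F'=F(V^m)$, and its valuation $w$ is $\fS_m$-invariant. Let $a\in V^m_\circ(R')$ be the tautological point. By Proposition~\ref{prop:bertini}, $(q,a)$ is an $F'$-point of $\cQ_\circ$. It gives an $\fS_m$-equivariant morphism
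\[ \nu:\Spec F'\to W. \]
Since $M$ is proper, the composition of $\nu$ with $W\to M$ extends over $R'$. Let $U\subset M$ be an affine open set containing the image of this extension.

Suppose that $f\in\cA_\chi(U)$. The permutations of $\chi$ sum to zero, so $\prod_{\tau\in\fS_m}\tau f$ lies in $\cA_0(U)$, and is integral over $\cO_M(U)$. Its pullback under $\nu$ therefore lies in $R'$. By equivariance, all the $\nu^*(\tau f)$ have the same valuation, so
\[ m!\,w(\nu^*f)=w\Big(\nu^*\prod_{\tau}\tau f\Big)\geq0. \]
It follows that $\nu$ extends to an $R'$-point of $W$. After a finite extension $R''$ of $R'$, our $F'$-point of $\cW$ extends to an $R''$-point. Together with $a$ this is an $R''$-point of $\cW\times V^m_\circ$ whose generic point lies in the closed substack $\cQ_\circ$. So it is an $R''$-point of $\cQ_\circ$, and its image in $\cQ$ extends $q$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}
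The CM line bundle of a family of quasimaps is the Deligne pairing
\[ \lambda=-\langle L,\ldots,L\rangle \]
of $n+1$ copies of $L=-(K_{X/B}+\Delta+cT)$. Up to a positive factor, it is minus the leading term in the Knudsen-Mumford expansion \cite{KM} of $\det H^0(kL)$. The same formula defines the CM line bundle of a family of pairs. Over $\cQ_a$ the sections $s(a_i)$ identify $L$ with $-(K_{X/B}+\Delta_a)$, and so they identify $\lambda$ with the pullback of $\Lambda_M$. In particular all stabilizers act trivially on a fixed multiple of $\lambda$. By \cite[Theorem 10.3]{Alper}, $\lambda$ descends to a $\mathbf{Q}$-line bundle $\Lambda$ on $Q$.

Let $Z$ be a component of the normalization of $Q_{\mathrm{red}}$, and write $Z_a$ for the preimage of $Q_a$. By the Nakai-Moishezon criterion for algebraic spaces \cite{Kollar90}, to show that $\Lambda$ is ample it is enough to show that its pullback to each such $Z$ is ample. Given a closed point $z\in Z$, we will find a section of a multiple of $\Lambda$ over $Z$, whose non-vanishing locus is an affine neighborhood of $z$.

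For $a\in V^m$, let $a^{(j)}$ be the tuple obtained by omitting $a_j$, and let
\[ I=\{a,a^{(1)},\ldots,a^{(m)}\}. \]
For general $a$, every $b\in I$ spans $V$ and satisfies $z\in Z_b$. Fix such an $a$. For sufficiently divisible $k$, choose $\theta\in H^0(M,k\Lambda_M)$ that is non-zero at the images of $z$ under all the morphisms $Z_b\to M$, $b\in I$. Its pullbacks are sections $\theta_b$ of $k\Lambda$ over $Z_b$.

\begin{prop}\label{prop:sections}
For $b\in I$, the section $\theta_b$ extends to a regular section on $Z$. If none of these extensions vanishes at a closed point $z'\in Z$, then $z'\in Z_a$.
\end{prop}
\begin{proof}
Since $Z$ is normal, both claims can be tested on curves. Let $R$ be the local ring of a smooth curve at a point $0$, with fraction field $F$. Consider a morphism $\Spec R\to Z$ sending $0$ to a given point $z'$, and the generic point into every $Z_b$. After a finite extension of $R$ it lifts to a family $q'\in\cQ(R)$, with total space $\cX'$. By Proposition~\ref{prop:closed}, the generic fiber lies in every $\cQ_b$. After a further extension, each of the pairs $(X_F,\Delta_b)$ extends to a family in $\cM(R)$. We denote its total space by $\cX_b$.

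Let $\cY$ be $\cX'$ or one of the $\cX_b$. We extend $\Delta$ to $\cY$ by closure, and we extend $T$ so that $s$ is regular and non-zero on the special fiber $\cY_0$. Then $s(x)$ vanishes to order $\mu_{\cY_0}(x)$ along $\cY_0$. So the extension $L_\cY$ of $L$ satisfies
\[ -(K_{\cY/R}+\overline{\Delta}_b)=L_\cY+c\,\mu_{\cY_0}(b)\,\cY_0 \]
for every $b\in I$, where the two sides are identified using the $s(b_i)$. In particular all of these divisors are $\mathbf{Q}$-Cartier and relatively ample.

The CM line bundles that we obtain all agree over $F$ with that of $q'$, which we denote by $\lambda'$. Write $\lambda'+d(\cY)[0]$ for the one defined by $L_\cY$, so that $d(\cX')=0$. The CM line bundle of the pair $(\cY,\overline{\Delta}_b)$ is then $\lambda'+d_b(\cY)[0]$, where
\begin{equation}\label{eq:d}
d_b(\cY)=d(\cY)-(n+1)vc\,\mu_{\cY_0}(b).
\end{equation}
By Lemma~\ref{lem:CM} below,
\begin{equation}\label{eq:CMmin}
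d_b(\cX_b)\leq d_b(\cY)
\end{equation}
for each of our models $\cY$. Taking $\cY=\cX'$ we get $d_b(\cX_b)\leq0$.

The section $\theta_b$ is regular with respect to the CM line bundle of $(\cX_b,\overline{\Delta}_b)$, since this family defines a morphism $\Spec R\to M$. As a section of $k\lambda'$, it therefore vanishes at $0$ to order at least $-k\,d_b(\cX_b)\geq0$. This proves the first claim.

Suppose now that no $\theta_b$ vanishes at $z'$. Then $d_b(\cX_b)=0$ for all $b\in I$. Applying \eqref{eq:CMmin} with $b=a^{(j)}$ and $\cY=\cX_a$ gives
\[ d_{a^{(j)}}(\cX_a)\geq0=d_a(\cX_a). \]
Let $\mu_i$ be the order of $s(a_i)$ along the special fiber of $\cX_a$. By \eqref{eq:d} this inequality says that
\[ \frac{1}{m-1}\sum_{i\neq j}\mu_i\leq\frac1m\sum_i\mu_i. \]
So every $\mu_j$ is at least the mean of the $\mu_i$, and the $\mu_i$ are all equal. Their minimum is zero because $a$ spans $V$, so they all vanish. Thus $\cX_a$ is a family in $\cQ_a(R)$, with the same generic fiber as $q'$. Since $Q$ is separated, the two families define the same morphism to $Q$. It follows that $z'\in Z_a$.
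\end{proof}

The inequality \eqref{eq:CMmin} is a case of CM minimization, for which see Hattori~\cite{Hattori} and Frey~\cite{Frey}. We include a proof of the version that we need, using the basis type divisor argument of Blum-Xu~\cite{BX}.

\begin{lem}\label{lem:CM}
Let $R$ be as above. Let $(\cX,\Gamma)$ and $(\cY,\Gamma')$ be flat projective families over $R$ with normal connected fibers, with effective boundaries having no vertical components, and with the same generic fiber. Suppose that $L_\cX=-(K_{\cX/R}+\Gamma)$ and $L_\cY=-(K_{\cY/R}+\Gamma')$ are $\mathbf{Q}$-Cartier and ample, and that $(\cX_0,\Gamma_0)$ is a K-semistable log Fano pair. Then the CM line bundles satisfy $\lambda_\cY=\lambda_\cX+d[0]$ with $d\geq0$.
\end{lem}
\begin{proof}
Let $t$ be a uniformizer, let $w=\ord_{\cY_0}$, and let $A=A_{\cX,\Gamma+\cX_0}(w)$. Since $w(t)=1$, the number $A$ is the discrepancy of $\cY_0$ with respect to $(\cX,\Gamma)$. So for sufficiently divisible $k$, a section $e$ of $kL_\cX$, viewed as a rational section of $kL_\cY$, has order $w(e)-kA$ along $\cY_0$.

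The modules $H^0(\cX,kL_\cX)$ and $H^0(\cY,kL_\cY)$ are lattices in the same $F$-vector space, of dimension $N_k=vk^n/n!+O(k^{n-1})$. Choose a basis $e_j$ of the first lattice, and integers $n_j$, such that the $t^{-n_j}e_j$ form a basis of the second. Then $n_j=w(e_j)-kA$. Let
\[ D=\frac{1}{kN_k}\sum_j\dv e_j. \]
Its restriction $D_0$ to $\cX_0$ is a basis type divisor. By K-semistability and Blum-Jonsson~\cite{BJ}, there are numbers $\delta_k\to1$, independent of the basis, such that $(\cX_0,\Gamma_0+\delta_kD_0)$ is log canonical. By inversion of adjunction~\cite{Kawakita} so is $(\cX,\Gamma+\cX_0+\delta_kD)$, and therefore $\delta_kw(D)\leq A$. It follows that
\[ \sum_jn_j=kN_k\big(w(D)-A\big)\leq o(k^{n+1}). \]
On the other hand $\sum n_j$ measures the relative position of the determinants of the two lattices. The Knudsen-Mumford expansion gives
\[ \sum_jn_j=-\frac{k^{n+1}}{(n+1)!}\,d+O(k^n), \]
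and so $d\geq0$.
\end{proof}

Consider now the section $\prod_{b\in I}\theta_b$ on $Z$. It is non-zero at $z$, and by Proposition~\ref{prop:sections} its non-vanishing locus is contained in $Z_a\cap\{\theta_a\neq0\}$. This last set is affine, being the preimage of the affine set $\{\theta\neq0\}\subset M$ under the affine morphism $Z_a\to M$. The non-vanishing locus of a section of a line bundle on an affine scheme is again affine. So we have found the required section, $\Lambda$ is ample, and $Q$ is projective.

It remains to consider the K-stable maps. The locus in $\cQ$ where the stabilizer has positive dimension is closed, so its image in $Q$ is closed. Let $Q^s$ be the complement of this image. Recall that stabilizers of closed points are reductive, and that a non-trivial morphism from $\Theta$ gives a non-trivial one-parameter subgroup in the stabilizer of its central fiber. Together with the proof of Proposition~\ref{prop:closed}, this shows that the preimage of $Q^s$ consists exactly of the K-stable quasimaps, and that each fiber over $Q^s$ is a single point. So $Q^s$ is their coarse moduli space.

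Finally, a quasimap in $\cQ_a$ is a map precisely when the divisors $D_{a_i}$ have no common point. The support of a Mumford divisor commutes with base change, so this is an open condition in families. The K-stable maps therefore correspond to an open subscheme of $Q^s$, and this completes the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{99}
\bibitem{Alexeev} V. Alexeev, \emph{Moduli spaces $M_{g,n}(W)$ for surfaces}, Higher-dimensional complex varieties (Trento, 1994), de Gruyter, 1996.
\bibitem{Alper} J. Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013).
\bibitem{AHH} J. Alper, D. Halpern-Leistner, and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. \textbf{234} (2023).
\bibitem{BBJ} R. Berman, S. Boucksom, and M. Jonsson, \emph{A variational approach to the Yau-Tian-Donaldson conjecture}, J. Amer. Math. Soc. \textbf{34} (2021).
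\bibitem{BJ} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).
\bibitem{BLX} H. Blum, Y. Liu, and C. Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. \textbf{171} (2022).
\bibitem{BLZ} H. Blum, Y. Liu, and C. Zhou, \emph{Optimal destabilization of K-unstable Fano varieties via stability thresholds}, Geom. Topol. \textbf{26} (2022).
\bibitem{BX} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019).
\bibitem{CRZ} I. Cheltsov, Y. Rubinstein, and K. Zhang, \emph{Basis log canonical thresholds, local intersection estimates, and asymptotically log del Pezzo surfaces}, Selecta Math. \textbf{25} (2019).
\bibitem{CKM} I. Ciocan-Fontanine, B. Kim, and D. Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. \textbf{75} (2014).
\bibitem{DSz} V. Datar and G. Sz\'ekelyhidi, \emph{K\"ahler-Einstein metrics along the smooth continuity method}, Geom. Funct. Anal. \textbf{26} (2016).
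\bibitem{DR} R. Dervan and J. Ross, \emph{Stable maps in higher dimensions}, Math. Ann. \textbf{374} (2019).
\bibitem{Don} S. Donaldson, \emph{K\"ahler metrics with cone singularities along a divisor}, Essays in mathematics and its applications, Springer, 2012.
\bibitem{Frey} G. Frey, \emph{A Yau-Tian-Donaldson correspondence for degenerations of Fano varieties}, arXiv:2610.39996.
\bibitem{Fujita} K. Fujita, \emph{A valuative criterion for uniform K-stability of $\mathbf{Q}$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).
\bibitem{FP} W. Fulton and R. Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Algebraic geometry (Santa Cruz, 1995), Amer. Math. Soc., 1997.
\bibitem{HH} K. Hashizume and M. Hattori, \emph{K-moduli of quasimaps and on quasi-projectivity of moduli of K-stable Calabi-Yau fibrations over curves}, preprint, 2025.
\bibitem{Hattori} M. Hattori, \emph{Minimizing CM degree and specially K-stable varieties}, Int. Math. Res. Not. (2024).
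\bibitem{HM} M. Hattori and Y. Maeda, \emph{K-moduli wall crossing for quasimaps to a projective variety}, arXiv:2610.10784.
\bibitem{Kawakita} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007).
\bibitem{KM} F. Knudsen and D. Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. \textbf{39} (1976).
\bibitem{Kollar90} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. \textbf{32} (1990).
\bibitem{Kollar} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.
\bibitem{Li} C. Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017).
\bibitem{LWX} C. Li, X. Wang, and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. \textbf{34} (2021).
\bibitem{LX} C. Li and C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014).
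\bibitem{LXZ} Y. Liu, C. Xu, and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).
\bibitem{RS} J. Ross and G. Sz\'ekelyhidi, \emph{Twisted K\"ahler-Einstein metrics}, Pure Appl. Math. Q. \textbf{17} (2021).
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{A remark on conical K\"ahler-Einstein metrics}, Math. Res. Lett. \textbf{20} (2013).
\bibitem{XuQM} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).
\bibitem{XuBook} C. Xu, \emph{K-stability of Fano varieties}, Cambridge University Press, 2025.
\bibitem{XZ} C. Xu and Z. Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. \textbf{192} (2020).
\bibitem{Zhuang} Z. Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. \textbf{226} (2021).
\end{thebibliography}

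\end{document}
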